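# Embedding dimensions of the projective spaces $\mathbb RP^6$ and $\mathbb RP^7$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the two smallest open cases of the embedding problem for real projective spaces. *In the smooth category $\mathbb RP^6$ does not embed into $\mathbb R^{10}$, while $\mathbb RP^7$ embeds into $\mathbb R^{11}$. So both spaces have embedding dimension 11. Also $\mathbb RP^{15}$ embeds smoothly into $\mathbb R^{23}$.* The lower bound comes from a secondary invariant of Hopf type. The upper bounds come from cancelling an obstruction to smoothing by a parametric connected sum.

## 1. Introduction and main results

We consider the Embedding Problem for projective spaces, which goes back to Hopf [Ho40]: *find the least number $e(n)$ such that $\mathbb RP^n$ embeds smoothly into $\mathbb R^{e(n)}$.* Known results are tabulated in [Da], and the low-dimensional cases are discussed in [Go11].

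For $n=1,\dots,5$ one has $e(n)=2,4,5,8,9$. The next two values lie beyond the reach of the main general method, which is the following. An embedding of an $n$-manifold $N$ into $\mathbb R^m$ gives an equivariant map from the deleted product $\widetilde N=\{(a,b)\in N\times N: a\ne b\}$ to $S^{m-1}$. For $2m\ge3n+3$ such a map conversely yields a smooth embedding [Ha63]. The pairs $(n,m)=(6,10)$, $(7,11)$, $(15,23)$ violate this inequality.

The best earlier results that we know of are as follows.

**Embedding Theorem.** *(a) [Da, Go11] We have $9\le e(6)\le11$, $\ 9\le e(7)\le12$ and $e(15)\le24$.*

*(b) [Re71] There are topological embeddings $\mathbb RP^7\to\mathbb R^{11}$ and $\mathbb RP^{15}\to\mathbb R^{23}$.*

**New Non-embedding Theorem.** *There is no smooth embedding $\mathbb RP^6\to\mathbb R^{10}$.*

The deleted product cannot detect this, because an equivariant map $\widetilde{\mathbb RP^6}\to S^9$ exists [Re71, Go11]. In particular, $\mathbb RP^6$ has a piecewise linear (PL) embedding into $\mathbb R^{10}$ [Sk07, Embedding Theorem (b)].

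**New Smoothing Theorem.** *Let $(n,m)=(7,11)$ or $(15,23)$. If a closed connected orientable smooth $n$-manifold PL embeds into $\mathbb R^m$, then it embeds smoothly into $\mathbb R^m$.*

**Corollary.** *We have $e(6)=e(7)=11$ and $e(15)\le23$.*

Indeed, in codimension at least 3 a topological embedding of a polyhedron can be approximated by a PL one [Br72]. So the Embedding Theorem (b) and the New Smoothing Theorem give $e(7)\le11$ and $e(15)\le23$. The New Non-embedding Theorem gives $11\le e(6)\le e(7)$.

We use two ideas of Skopenkov [Sk07], who studied these dimensions in the PL category. The first is that just below the range of the deleted product one should look for a secondary obstruction, his $\beta$-invariant, which behaves like a Hopf invariant. Our invariant is defined differently, by a functional Steenrod square of a double point manifold, but we keep the name. The second is that an obstruction lying in a homology group of $N$ can be cancelled by parametric connected sum with a knotted torus built from an element of Hopf invariant one. We apply this to the obstruction to smoothing.

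The other tools are classical: double point bordism classes [HQ74, Ko81], the dihedral model of the deleted product of $\mathbb RP^n$ [Han68, Fe72], functional and secondary operations on Thom classes [St49, MP64], and smoothing theory [Ha66, Ha67, RS68]. The analogous smoothing problem for 4-manifolds in $\mathbb R^7$ is treated in [BH70, Fa94].

**Conjecture.** *There is no smooth embedding $\mathbb RP^{14}\to\mathbb R^{22}$, so that $e(14)=e(15)=23$.*

Our proof does not carry over to this case, because $\mathbb RP^{14}$ does not immerse into $\mathbb R^{21}$ [Da].

## 2. Proofs

Except in the last subsection, $N=\mathbb RP^6$ and $x$ is the generator of $H^1(N)$. Omitted coefficients are $\mathbb Z_2$.

We write $X^\xi$ for the Thom spectrum of a virtual bundle $\xi$ over $X$. For a closed manifold $M$ let $[M]:S^0\to M^{-TM}$ be the Pontryagin–Thom map and $U_M$ the Thom class of $-TM$. Thus $Sq\,U_N=(1+x)U_N$.

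### Definition of the $\beta$-invariant

Let $T$ be a spectrum with classes $U\in H^{-3}(T)$ and $U'\in H^{-2}(T)$ such that
$$Sq^4U+Sq^3U'=0.$$
Let $h:S^0\to T$ be zero in homology. Then $U,U'$ extend uniquely to classes $\overline U,\overline U'$ on the cone $T\cup_he^1$, and the cell $e^1$ represents a non-zero cohomology class. Define $\beta(h;U,U')\in\mathbb Z_2$ by
$$Sq^4\overline U+Sq^3\overline U'=\beta(h;U,U')\,[e^1].$$
This functional operation is additive in $h$ and natural in $(T,U,U')$. Naturality gives the following rule.

(R) *Suppose that $h=\psi\circ[M]$ for a map $\psi:M^{-TM}\to T$. If $\overline U,\overline U'$ are any extensions of $U,U'$ to the cone of $\psi$ and $Sq^4\overline U+Sq^3\overline U'=\delta(zU_M)$, then $\beta(h;U,U')=\langle z,[M]\rangle$.*

Let $V$ be the space of orthonormal pairs $(u,v)$ in $\mathbb R^7$. The dihedral group $D$ of order 8 acts on $V$. It is generated by the sign changes of $u$ and of $v$ and by the swap of $u$ and $v$. We use three representations of $D$:

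- $\rho$ is the standard 2-dimensional representation;
- $\sigma$ is the character equal to $-1$ on each of the two sign changes and to $+1$ on the swap;
- $\tau$ is the character equal to $+1$ on the sign changes and to $-1$ on the swap.

Let the swap act on $[0,\pi/2]$ by $\theta\mapsto\pi/2-\theta$, and let the sign changes act trivially. Put
$$Q:=(V\times[0,\pi/2])/D.$$
Send $(u,v,\theta)$ to the pair of lines spanned by $u\cos\theta\pm v\sin\theta$. This identifies $\operatorname{Int}Q$ with the space of unordered pairs of distinct points of $N$, and $\partial Q$ with the projectivization $P(TN)$. The double cover $X\to Q$ defined by $\sigma$ is the complement in $N\times N$ of an open tubular neighborhood of the diagonal.

Denote the bundles over $Q$ associated with $\rho,\sigma,\tau$ by the same letters. Put
$$t=w_1(\sigma),\qquad s=w_1(\tau),\qquad \ell=w_1(\rho)=s+t,\qquad c=w_2(\rho).$$
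In $H^*(BD)$ we have $st=0$.

Since $TN\oplus1$ is the sum of seven tautological line bundles, $TQ\oplus1\oplus\sigma\cong7\rho$. Hence the virtual bundle $\eta:=9\sigma-TQ$ has rank $-3$, and in degrees less than 8
$$w(\eta)=(1+t)^{10}(1+\ell+c)^{-7}=(1+t^2)(1+\ell+c).\tag{1}$$
So for the Thom class $U$ of $\eta$ we have $Sq^4U=t^2cU=Sq^3(tU)$.

A *monomorphism* is a fiberwise linear injective map $\varphi:TN\to\mathbb R^9$. It defines a nowhere zero section of $9\sigma$ over $\partial Q$. Extend this section generically over $Q$. The zero set is a closed 3-manifold with normal bundle $9\sigma$. It represents an element $h(\varphi)\in\pi_0(Q^\eta)$, which is independent of the extension. When $h(\varphi)$ is zero in homology, put
$$\beta(\varphi):=\beta(h(\varphi);U,tU).$$

### Properties of the $\beta$-invariant and proof of the New Non-embedding Theorem

**$\beta$-invariant Theorem.** *The number $\beta(\varphi)$ is defined for every monomorphism $\varphi:TN\to\mathbb R^9$, and the following hold.*

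*(non-triviality) There is a monomorphism $\varphi_0$ with $\beta(\varphi_0)=1$.*

*(invariance) For every monomorphism $\varphi_1$ we have $\beta(\varphi_1)=\beta(\varphi_0)$.*

*(obstruction) If $N$ embeds smoothly into $\mathbb R^{10}$, then $\beta(\varphi)=0$ for some monomorphism $\varphi$.*

The New Non-embedding Theorem follows at once. The three properties are proved in the next two subsections.

### Proof of the non-triviality

Write $\mathbb R^7=\operatorname{Im}\mathbb H\oplus\mathbb H$ and $\mathbb R^9=\operatorname{Im}\mathbb H\oplus\mathbb C\oplus\mathbb H$. For $u=(u_1,u_2)$ and $v=(v_1,v_2)$ forming an orthonormal pair, put
$$b(u,v):=(u_1v_1-\bar v_2u_2,\ \ 0,\ \ v_2u_1-u_2v_1).$$
This is the octonion product $uv$. So it is a unit vector, and $b(v,u)=-b(u,v)$. Regarding $v$ as a tangent vector at $[u]\in N$, we obtain a monomorphism $\varphi_0$.

Let $\hat u\in\mathbb C$ be the number whose real and imaginary parts are the $j$- and $k$-coordinates of $u_1$. Define a symmetric bilinear map $p=(p',p'',p''')$ by
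$$p(u,v):=\big(\operatorname{Im}(u_1iv_1),\ \ \hat u\hat v,\ \ (v_2u_1+u_2v_1)i\big).$$
Observe that
$$(p',p'')\ne0\quad\text{if }u_1\ne0\text{ and }v_1\ne0.\tag{2}$$
Indeed, if $u_1iv_1$ is real, then $u_1i$ and $iv_1$ are imaginary. So $u_1,v_1\perp i$, and $\hat u\hat v\ne0$.

The formula
$$\Phi(u,v,\theta):=\cos2\theta\cdot b(u,v)+\sin2\theta\cdot p(u,v)$$
defines a section of $9\sigma$ over $Q$ extending $\varphi_0$.

*Step 1. The zero set of $\Phi$ is $M:=\{u_1=v_1=0,\ \theta=\pi/4\}$.*

At a zero we have $p=\lambda b$ with $\lambda=-\cot2\theta$. The third component of this equation reads
$$v_2u_1=u_2v_1\zeta,\qquad\text{where }\zeta=\frac{\lambda+i}{\lambda-i}.$$
Since $|\zeta|=|u|=|v|=1$, it follows that $|u_1|=|v_1|=:r$.

Suppose that $r>0$. Then $v_2=u_2v_1\zeta u_1^{-1}$. So the first component of $b$ is
$$b'=u_1(1+\kappa\bar\zeta)v_1,\qquad\text{where }\kappa=(1-r^2)/r^2\ge0.$$
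As $b'$ is imaginary,
$$|p'|^2=\lambda\langle p',b'\rangle=\lambda\langle u_1iv_1,\ u_1(1+\kappa\bar\zeta)v_1\rangle=-\frac{2r^4\kappa\lambda^2}{1+\lambda^2}\le0.$$
Thus $p'=0$. Also $p''=\lambda\cdot0=0$, contradicting (2). Hence $r=0$, so $p=0$ and $\theta=\pi/4$. Conversely, $\Phi$ vanishes on $M$.

*Step 2. The local form of $\Phi$.*

The 5-manifold $M$ is the quotient by $D$ of the space of orthonormal pairs $(u_2,v_2)$ in $\mathbb H$. Put $z:=\bar u_2v_2$, a unit imaginary quaternion. In the normal coordinates $\theta'=\theta-\pi/4$, $u_1$, $v_1$, the linear part of $\Phi$ along $M$ is
$$L=\big(-2\theta'z,\ \ 0,\ \ u_2(zu_1+v_1)i\big).$$
Its kernel is the plane bundle $K=\{\theta'=0,\ u_1\perp z,\ v_1=-zu_1\}$. Its cokernel is the rank 4 bundle $F$ with fiber $z^\perp\oplus\mathbb C\subset\operatorname{Im}\mathbb H\oplus\mathbb C$. We have
$$K\oplus4\sigma\cong3\rho\qquad\text{and}\qquad F\oplus\tau\cong5\sigma.$$

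On $K$ the vectors $u_1,v_1$ are orthogonal, have equal length and lie in $z^\perp$. Therefore $p'=-\langle u_1,i\rangle v_1-\langle v_1,i\rangle u_1\in z^\perp$. So the quadratic part of the $F$-component of $\Phi$, restricted to $K$, is $q=(p',p''):K\to F$. By (2) it vanishes only on the zero section.

Split a normal vector as $y+k$ with $y\perp K$ and $k\in K$. Consider the linear homotopy from $\Phi$ to $L(y)+q(k)$. A zero of this homotopy near $M$ satisfies $|y|=O(|k|^2)$, and then $q(k)=O(|k|^3)$. So it lies on $M$. Thus we may compute $h(\varphi_0)$ from $L(y)+q(k)$.

The quarter turn $(u_1,v_1)\mapsto(v_1,-u_1)$ of $K$ changes the sign of $q$. Hence $q$ is the squaring map $K\to K^2$ followed by a linear injection $K^2\to F$. Here $K^2$ is the traceless symmetric square of $K$, whose unit circle bundle is $P(K)$.

Write $F=K^2\oplus E$ and $\eta_0:=-TM-K$. Then $\eta|_M=K^2+E+\eta_0$, and $h(\varphi_0)$ is the composition
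$$S^0\xrightarrow{[M]}M^{K+\eta_0}\xrightarrow{\ \psi\ }M^{K^2+\eta_0}\longrightarrow M^{K^2+E+\eta_0}\longrightarrow Q^\eta,\tag{3}$$
where $\psi$ is induced by squaring. Since $\psi$ has degree 2 on the fibers, $h(\varphi_0)$ is zero in homology.

*Step 3. The calculation.*

We have $w(K^2)=1+w_1(K)=1+\ell$. So
$$w(E)=\frac{(1+t)^5}{(1+s)(1+\ell)}=1+s^2.$$
Let $U_0$ be the Thom class of $\eta_0$, and put $Z:=w_2(E)U_0=s^2U_0$. In (3) the class $U$ pulls back to $U_{K^2}Z$. The class $tU$ pulls back to zero, because $st=0$. By (1) and the Wu formula for the Euler class $w_2(E)$,
$$Sq\,Z=\frac{w(\eta)}{1+\ell}\,Z,\qquad\text{so}\qquad Sq^3Z=\ell cZ\quad\text{and}\quad Sq^4Z+\ell\,Sq^3Z=t^2cZ=0.$$

The cone of the squaring map $M^K\to M^{K^2}$ is the suspension of the cone of the double cover $S(K)\to P(K)$. The latter cone is the Thom space of the tautological line bundle over $P(K)$. The suspension $W$ of its Thom class extends $U_{K^2}$.

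Since $W$ is the suspension of a 1-dimensional class, $Sq^jW=0$ for $j\ge2$. Since squaring has degree 2 on the fibers, $Sq^1W=\ell W+\delta U_K$. Therefore in the cone of $\psi$
$$Sq^4(WZ)=W(Sq^4Z+\ell\,Sq^3Z)+\delta(U_K\,Sq^3Z)=\delta(s^2\ell c\,U_M).$$
By (R), and since $s^2\ell=s\ell^2$,
$$\beta(\varphi_0)=\langle\ell^2sc,[M]\rangle.$$

The map $(u_2,v_2)\mapsto[z]$ is a fibration $M\to\mathbb RP^2$, and $\ell$ is the pullback of the generator of $H^1(\mathbb RP^2)$. The fiber is the lens space $S^3/\mathbb Z_4$. On it $s$ and $c$ generate $H^1$ and $H^2$, so $sc$ generates $H^3$. Hence $\beta(\varphi_0)=1$. $\square$

### Proofs of the invariance and of the obstruction property

Both proofs rest on the vanishing of $Sq^4$ on 3-dimensional classes of a space.

**Instability Lemma.** *Let $Y\to N$ be a fibration with sections $\varphi_0,\varphi_1$ such that $\varphi_1^*=0$ on $H^j(Y,\varphi_0N)$ for $j\le6$. Then the composition*
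$$g:S^0\xrightarrow{[N]}N^{-TN}\xrightarrow{\varphi_1}(Y,\varphi_0N)^{-TN}$$
*is zero in homology. For $a\in H^3(Y,\varphi_0N)$ the following hold.*

*(a) If $Sq^2a=0$, then $\beta(g;aU_N,0)=0$.*

*(b) If $Sq^2Sq^1a=x^2Sq^1a$, then $\beta(g;aU_N,Sq^1(aU_N))=0$.*

*Proof.* The first assertion is the hypothesis for $j=6$.

Let $y$ be any 3-dimensional class of a pair of spaces over $N$. Put $r(y):=Sq^2Sq^1y+x^2Sq^1y$. From $Sq^4y=0$, $Sq\,U_N=(1+x)U_N$ and the Cartan formula we get
$$Sq^4(yU_N)=x\,Sq^3y\cdot U_N,\tag{4}$$
$$Sq^2Sq^1(yU_N)=\big(r(y)+x^2Sq^1y+x\,Sq^2y+x^3y\big)U_N.\tag{5}$$
Applying $Sq^1$ to (5) gives $Sq^3Sq^1(yU_N)=Sq^1(r(y)U_N)+x\,Sq^3y\cdot U_N$. Hence
$$Sq^4(yU_N)+Sq^3Sq^1(yU_N)=Sq^1(r(y)U_N).\tag{6}$$
Formulas (4) and (6) for $y=a$ show that the operations in (a) and (b) are defined.

Replace $Y$ by the mapping cylinder of $\varphi_1$. Lift $a$ to $\bar a\in H^3(Y,\varphi_0N\sqcup N)$. We apply (R) with the extension $\bar aU_N$.

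(a) We have $Sq^2\bar a=\delta z$ for some $z\in H^4(N)$. By (4), $Sq^4(\bar aU_N)=\delta(x\,Sq^1z\cdot U_N)$. This is zero because $Sq^1x^4=0$.

(b) We have $r(\bar a)=\delta z$ for some $z\in H^5(N)$. By (6), the class to be evaluated is $\delta\,Sq^1(zU_N)$. This is zero because $Sq^1(x^5U_N)=(x^6+x^6)U_N=0$. $\square$

*Proof of the invariance.* Let $Y\to N$ be the bundle of linear injections of tangent spaces into $\mathbb R^9$. Its fiber is homotopy equivalent to the Stiefel manifold $V_{9,6}$. Monomorphisms are the sections of $Y$.

Put $P:=\partial Q=P(TN)$. A point of $P\times_NY$ determines two non-zero vectors in a fiber of $9\sigma$, one given by the point of $Y$ and the other by $\varphi_0$. Join them by a segment. Together with the Pontryagin–Thom collapse along the fibers of $P\to N$, this gives a map over $N$
$$\mu:(Y,\varphi_0N)^{-TN}\longrightarrow P^{9\sigma-TP-1}=P^\eta.$$
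Place the linear homotopy from $\varphi_0$ to $\varphi_1$ on a collar of $\partial Q$. This shows that $h(\varphi_1)-h(\varphi_0)$ is, up to sign, the image of $\mu\circ g$ in $\pi_0(Q^\eta)$, with $g$ as in the Instability Lemma.

Define $a\in H^3(Y,\varphi_0N)$ by $\mu^*U=aU_N$. The bottom sphere $S^3\subset V_{9,6}$ is obtained by varying the last vector of the frame. Over it exactly one of our segments passes through zero, and it does so transversally. So $a$ restricts to the generator of $H^3(V_{9,6})$.

On $P$ we have $s=0$ and $c=x(x+t)$. So by (1), $Sq^1U=tU$ and $Sq^2U=(t^2+xt+x^2)U$. Hence
$$Sq^2Sq^1U+x\,Sq^2U+x^3U=0.$$
Apply the $H^*(N)$-linear map $\mu^*$ and use (5). We obtain $Sq^2Sq^1a=x^2Sq^1a$.

The class $x^3$ does not satisfy this relation, since $Sq^2x^4=0\ne x^6$. So $\varphi_1^*a=0$. The classes $a,Sq^1a,Sq^2a,Sq^3a$ restrict to a basis of $\widetilde H^*(V_{9,6})$ in degrees at most 6. So they span $H^*(Y,\varphi_0N)$ over $H^*(N)$ in these degrees, and $\varphi_1^*$ vanishes there.

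Thus $g$ is zero in homology, and $\beta(\varphi_1)$ is defined. Since $tU=Sq^1U$ on $P$, the Instability Lemma (b) gives $\beta(\varphi_1)-\beta(\varphi_0)=0$. $\square$

**Normal Field Lemma.** *Every rank 4 vector bundle $\xi$ over $N$ with $w(\xi)=1+x$ has a nowhere zero section.*

*Proof.* Stabilization $\pi_j(S^3)\to\pi^S_{j-3}$ is bijective for $j\le5$, and $\dim N=6$. So it suffices to show that the stable Euler class of $\xi$ vanishes. It lies in the stable cohomotopy group $\pi^0(N^{-\xi})$, and we show that this group is zero.

Let $\widetilde{\mathbb Z}$ be the orientation sheaf of $N$. In the Atiyah–Hirzebruch spectral sequence the contributing groups are $H^4(N;\widetilde{\mathbb Z})=0$, $H^5(N)$ and $H^6(N)$. The last two receive differentials $d_2$ from $H^3(N;\widetilde{\mathbb Z})\cong\mathbb Z_2$ and from $H^4(N)$. These are given by $Sq^2$ in $H^*(N^{-\xi})$, and the generator of $H^3(N;\widetilde{\mathbb Z})$ reduces to $x^3$. Since $w(-\xi)=(1+x)^7$,
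$$Sq^2(x^jU_{-\xi})=\binom{j+7}2x^{j+2}U_{-\xi}.$$
The coefficient is odd for $j=3,4$. So both differentials are onto. $\square$

*Proof of the obstruction property.* Let $f:N\to\mathbb R^{10}$ be a smooth embedding. By the Normal Field Lemma it has a unit normal field $\nu$. Let $e$ be the last basis vector of $\mathbb R^{10}$.

The map $\nu:N\to S^9$ is null-homotopic. So there is a homotopy $A_r:N\to SO_{10}$ with $A_0=1$ and $A_1\nu=e$. Then $\varphi:=A_1\circ df$ takes values in $e^\perp=\mathbb R^9$. We prove that $\beta(\varphi)=0$.

*Passing to ordered pairs.* The Gauss map of $f$ is an equivariant map $X\to S^9$, given on $\partial X$ by $df$. Add the homotopy $A_r\circ df$ on a collar. We get an equivariant map $\Psi:X\to S^9$ given on $\partial X$ by $\varphi$. We may assume that $\pm e$ are regular values.

The projection of $\Psi$ to $\mathbb R^9$ is a section of $9\sigma$ extending $\varphi$. Its zero set is the diffeomorphic image of $\Psi^{-1}(-e)$. So $h(\varphi)$ is the image of the class $h^\circ\in\pi_0(X^{9-TX})$ of $\Psi^{-1}(-e)$.

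Extend $\Psi$ over the tubular neighborhood of the diagonal by sending a tangent vector $w$, $|w|\le1$, to the direction of $\varphi(w)+(1-|w|)e$. This creates no new preimages of $-e$. Undoing the homotopy $A_r$, we see that the extension is homotopic to
$$\Psi':N\times N\to S^9,\qquad\Psi'(n_1,n_2)=\frac{f'n_1-fn_2}{|f'n_1-fn_2|},\qquad\text{where }f'=f+\varepsilon\nu.$$
Let $h'\in\pi_0\big((N\times N)^{9-T(N\times N)}\big)$ be the class of a regular preimage of $\Psi'$. It is the image of $h^\circ$.

Let $y$ be the class $x$ on the second factor, and let $\iota$ generate $H^9(S^9)$. The class $\Psi'^*\iota$ is a linear combination of $x^3y^6$, $x^4y^5$, $x^5y^4$, $x^6y^3$, and it is annihilated by $Sq^1$ and $Sq^2$. The condition on $Sq^2$ excludes the first and the last monomials. The condition on $Sq^1$ then excludes the other two. So
$$\Psi'^*\iota=0.\tag{7}$$
Hence $h'$ is zero in homology. So is $h^\circ$, because $H_3(X)\cong H_3(N\times N)$.

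On $X$ we have $t=0$. On $N\times N$ the Thom class satisfies $Sq\,U=(1+x)(1+y)U$, so $Sq^4U=0$. By naturality,
$$\beta(\varphi)=\beta(h^\circ;U,0)=\beta(h';U,0).$$

*Factoring through the complement.* Let $C:=\mathbb R^{10}-fN$, and let $*\in C$ be a point far away in the direction $e$. The direction from a point of $fN$ to a point of $C$ defines a map $\Gamma:C\times N\to S^9$. It sends $*\times N$ into a hemisphere, and $\Psi'=\Gamma\circ(f'\times\mathrm{id})$.

Take $Y=N\times C$ with the sections $(\mathrm{id},*)$ and $(\mathrm{id},f')$. The map $\Gamma$ and the Pontryagin–Thom map of the second factor $N$ give a map over $N$
$$\mu:(Y,N\times*)^{-TN}\to(N\times N)^{9-T(N\times N)}\qquad\text{such that}\qquad h'=\mu\circ g.$$
We have $\mu^*(y^jU)=a_jU_N$, where $a_j\in H^{3+j}(C,*)$ is the slant product of $\Gamma^*\iota\cdot y^j$ with $[N]$.

By Alexander duality, $a_0,\dots,a_3$ span $H^*(C,*)$ in degrees at most 6. By (7), $f'^*a_j=0$. So the hypothesis of the Instability Lemma holds.

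Applying $\mu^*$ to $Sq^2U=xyU$ gives $Sq^2a_0+x\,Sq^1a_0=xa_1$ in $H^*(N)\otimes H^*(C)$. Hence $Sq^2a_0=0$. By the Instability Lemma (a),
$$\beta(h';U,0)=\beta(g;a_0U_N,0)=0.\qquad\square$$

### Parametric connected sum and proof of the New Smoothing Theorem

Now let $q\in\{4,8\}$, $n=2q-1$ and $m=n+q$, and let $N$ be any closed connected orientable smooth $n$-manifold. As usual, we identify PL and piecewise smooth embeddings up to isotopy.

Let $G_r$ be the monoid of self-equivalences of $S^{r-1}$, and $F_r\subset G_{r+1}$ the monoid of based self-equivalences of $S^r$. Let $\widetilde{PL}_r$ be the structure group of rank $r$ block bundles. Let $C^r_j$ be Haefliger's group of smooth knots $S^j\to S^{j+r}$. We use the following facts, in which $r\ge3$.

(S1) [RS68] $\widetilde{PL}_{r'}/\widetilde{PL}_r\simeq G_{r'}/G_r$ for $r\le r'\le\infty$.

(S2) [Ha66, Ha67, RS68] Let $B_r$ be the homotopy pullback of $B\widetilde{PL}_r\to BPL\leftarrow BO$. For a codimension $r$ PL embedding of a smooth manifold into Euclidean space, the normal block bundle and the smooth structure define a map of the manifold to $B_r$. The embedding is isotopic to a smooth one if this map lifts to $BO_r$. Moreover,
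$$\pi_{j+1}(B_r,BO_r)\cong\pi_{j+1}(G/G_r,O/O_r)\cong C^r_j.$$

(S3) [Ha66] There is an exact sequence $C_j^{r+1}\to\pi_j(F_r,G_r)\to C^r_{j-1}$. Its second map is induced by $F_r/G_r\to G/G_r$.

(S4) [Ha66, Mi72] We have $C_j^r=0$ for $j<2r-3$. For $q\in\{4,8\}$ we have $C^q_{2q-3}\cong\mathbb Z_2$ and $C^q_{2q-2}=0$.

By (S2) and (S4), a PL embedding $f:N\to\mathbb R^m$ has exactly one obstruction to smoothing,
$$\varkappa(f)\in H^{n-1}(N;C^q_{n-2})\cong H_1(N;\mathbb Z_2).$$

**Non-triviality Lemma.** *There is a PL embedding $g:S^1\times S^{n-1}\to\mathbb R^m$ with $\varkappa(g)\ne0$.*

*Proof.* Put $j=n-1=2q-2$. Let $\vartheta\in\pi_j(F_q)=\pi_{3q-2}(S^q)$ be the composition of the Hopf map $S^{2q-1}\to S^q$ with its $(q-1)$-fold suspension. Its stable class is $\nu^2$ for $q=4$ and $\sigma^2$ for $q=8$, in the notation of [To62].

We claim that $\vartheta$ does not come from $\pi_j(G_q)$. The evaluation $G_q\to S^{q-1}$ has a section passing through $SO_q$, and $\pi_j(SO)=0$. So the stable image of $\pi_j(G_q)$ equals that of $\pi_j(F_{q-1})=\pi_{3q-3}(S^{q-1})$. By [To62], the stable image of $\pi_9(S^3)$ is zero, and that of $\pi_{21}(S^7)$ is $\{0,\kappa\}$. These do not contain $\nu^2$ and $\sigma^2$, respectively, which proves the claim.

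By (S4), $C^{q+1}_j=0$. So by (S3) the image of $\vartheta$ in $C^q_{j-1}$ is non-zero.

Since $q-1\ge3$, (S1) turns the image of $\vartheta$ in $\pi_j(G_{q+1}/G_{q-1})$ into a block bundle $\zeta$ of rank $q-1$ over $S^j$ with a trivialization of $\zeta\oplus2$. This gives a PL embedding
$$D^2\times S^j\subset D^{q+1}\times S^j\subset\mathbb R^m$$
with normal block bundle $\zeta$. Let $g$ be its restriction to $S^1\times S^j$.

The normal block bundle of $g$ is $\zeta\oplus1$. Its stable vector bundle structure is given by the chosen trivialization. So the map $*\times S^j\to B_q$ represents the image of $\vartheta$ under $\pi_j(F_q)\to\pi_j(G/G_q)\to\pi_j(B_q)$. Therefore the value of $\varkappa(g)$ on $*\times S^j$ is the image of $\vartheta$ in $C^q_{j-1}$, which is non-zero. $\square$

We recall the parametric connected sum from [Sk07, §2]. Let $\gamma:S^1\times D^{n-1}\to N$ be a smooth embedding. Since $m\ge n+3$, the Standardization Lemma (a) of [Sk07] makes any PL embedding $f:N\to S^m$ isotopic to one with the following two properties:

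- $f\circ\gamma$ is the standard embedding into the lower hemisphere;
- $f(N-\operatorname{im}\gamma)$ lies in the open upper hemisphere.

Do the same for an embedding $g:S^1\times S^{n-1}\to S^m$ and the subset $S^1\times D^{n-1}_-$. Rotate $g$ so that the hemispheres are exchanged. The embedding $f\#_\gamma g:N\to S^m$ equals $f$ outside $\operatorname{im}\gamma$. On $\operatorname{im}\gamma$ it equals the rotated restriction of $g$ to $S^1\times D_+^{n-1}$.

**$\#$-additivity Lemma.** *If $\varkappa(g)\ne0$, then $\varkappa(f\#_\gamma g)=\varkappa(f)+[\gamma]$ in $H_1(N;\mathbb Z_2)$.*

*Proof.* Insert a product collar along the equator. Then both standardized embeddings are smooth on neighborhoods of their standard parts. So their obstructions are represented by cocycles supported in the upper hemispheres.

The obstruction cocycle is local. Hence the cocycle of $f\#_\gamma g$ is the sum of the cocycle of $f$ and the cocycle of $g$ transported to $\operatorname{im}\gamma$. The latter represents the non-zero element of
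$$H^{n-1}(S^1\times D^{n-1},\,S^1\times S^{n-2})\cong H^{n-1}(S^1\times S^{n-1})\cong\mathbb Z_2.$$
This element is Poincaré dual to the core circle. $\square$

*Proof of the New Smoothing Theorem.* Take a PL embedding $f:N\to\mathbb R^m$. Since $N$ is connected and orientable, $\varkappa(f)\in H_1(N;\mathbb Z_2)$ is represented by the core of a smooth embedding $\gamma:S^1\times D^{n-1}\to N$. Take $g$ given by the Non-triviality Lemma. By the $\#$-additivity Lemma, $\varkappa(f\#_\gamma g)=0$. So $f\#_\gamma g$ is isotopic to a smooth embedding. $\square$
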